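\documentclass[11pt,reqno]{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lm}{Lemma}
\numberwithin{lm}{section}
\newtheorem*{tm*}{Theorem}
\newtheorem*{mtm}{Main Theorem}
\newtheorem{mcl}{Corollary}
\theoremstyle{definition}
\newtheorem*{df}{Definition}

\newcommand{\St}{\mathrm{St}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Ep}{\mathrm{Ep}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\renewcommand{\labelenumi}{\theenumi{\rm)}}
\renewcommand{\theenumi}{\alph{enumi}}

\title[A higher Kazhdan property]{A higher Kazhdan property for linear and symplectic groups over rings}
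\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in each degree the cohomology of an elementary linear or symplectic group of large rank over a finitely generated commutative ring vanishes for all unitary representations without fixed vectors. We also exhibit an infinite finitely generated group whose unitary cohomology vanishes in every positive degree.
\end{abstract}

\maketitle

\section*{Introduction}

This paper extends to all cohomological degrees the theorem that linear and symplectic groups over finitely generated rings have Kazhdan's property~(T). Recall that a countable group $\Gamma$ has~(T) exactly when $H^1(\Gamma,V)=0$ for every unitary representation $V$ (see~\cite{BHV}). For the ``universal lattices'' $\SL_n(\ZZ[t_1,\ldots,t_m])$ this is due to Shalom and Vaserstein~\cite{Sh2,Va}. The general result reads as follows (see~\cite{EJ,EJK}).

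\begin{tm*}[Ershov, Jaikin-Zapirain, Kassabov]
Let $R$ be a finitely generated associative ring and $n\geq3$. Then the Steinberg group $\St_n(R)$ has property~{\rm(T)}. If $R$ is commutative, then so does $\St\Sp_{2n}(R)$.
\end{tm*}

Over the integers the vanishing continues in higher degrees (see~\cite{BS}).

\begin{tm*}[Bader, Sauer]
If $V$ is a unitary representation of $\SL_n(\ZZ)$ without non-zero fixed vectors, then $H^q(\SL_n(\ZZ),V)=0$ for $q\leq n-2$.
\end{tm*}

This result, like the earlier ones of Garland~\cite{Ga} and Dymara--Januszkiewicz~\cite{DJ}, depends on an ambient locally compact group or a locally finite building. For a general ring one has neither. One does have algebraic $\K$-theory, which describes cohomology with {\it trivial} coefficients. In degree two the relevant group is the non-stable $\K_2$. For commutative rings it is central in the Steinberg group, by van der Kallen~\cite{vdK} in the linear case and by Lavrenov~\cite{L1} in the symplectic one. For polynomial rings the linear $\K_2$ was determined by Tulenbaev~\cite{Tu}, and the symplectic one obeys Lavrenov's local--global principle~\cite{L2}, which was our starting point. We show that in large rank $\K$-theory accounts for {\it all} the unitary cohomology.

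Let $\X_n(R)$ be the Volodin space of type $\mathrm A_{n-1}$ or $\mathrm C_n$. It is the union of the classifying spaces of the standard unipotent subgroups, and its fundamental group is $\St_n(R)$ or $\St\Sp_{2n}(R)$. Put $N(j)=2j^2+5j+4$.

\begin{mtm}
Let $R$ be a finitely generated associative ring with $1$, commutative in the symplectic case, and let $j\geq1$.
\begin{enumerate}
\item If $n\geq N(j)$, then $H^q(\X_n(R),V)=0$ for $1\leq q\leq j$ and every unitary representation $V$ of the Steinberg group.
\item Let $R$ be commutative of Krull dimension $d$, let $n\geq N(j)+d$, and let $\Gamma$ be $\E_n(R)$ or $\Ep_{2n}(R)$. Then $H^q(\Gamma,V)=0$ for $q\leq j$ and every unitary representation $V$ with $V^\Gamma=0$.
\end{enumerate}
\end{mtm}

In the language of~\cite{BS}, part b) says that $\Gamma$ has property~$(\mathrm T_j)$. It applies to $\SL_n$ and $\Sp_{2n}$ over $\ZZ[t_1,\ldots,t_m]$, since these groups are elementary~\cite{Su1,GMV}. In degree two the dimension plays no role.

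\begin{mcl}\label{two}
Let $R$ be as in the Main Theorem and $n\geq22$. The second cohomology of $\St_n(R)$ and of $\St\Sp_{2n}(R)$ vanishes for all unitary representations. If $R$ is commutative, $\Gamma$ is $\E_n(R)$ or $\Ep_{2n}(R)$, and $\K_2$ is the kernel of the map from the Steinberg group to $\Gamma$, then $H^2(\Gamma,V)\cong\Hom(\K_2,V^\Gamma)$ for every unitary $V$.
\end{mcl}

\begin{mcl}\label{frob}
For $n\geq22$ and every $m$, the group $\SL_n(\ZZ[t_1,\ldots,t_m])$ is Frobenius stable in the sense of~\cite{DGLT}. So is $\St_n(R)$ for every finitely presented ring $R$.
\end{mcl}

The proof of part b) also gives a single group which works in all degrees. We know of no earlier infinite countable example.

\begin{mcl}\label{leav}
Let $L$ be the Leavitt algebra $L_{\mathbb F_2}(1,2)$. The group $L^\times$ is infinite and finitely generated, and $H^q(L^\times,V)=0$ for all $q\geq1$ and all unitary representations $V$.
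\end{mcl}

We do not expect the quadratic bound to be optimal, and in degrees above two we do not remove $d$ from part b).

Several ideas below are borrowed. Deducing exactness from angles between subspaces goes back to~\cite{Ga,DJ}. Spectral measures of unipotent subgroups are used as in~\cite{Sh1,Ka}, and playing two opposite subgroups against each other is in the spirit of~\cite{Sh2,Mi}. Commuting subgroups with a spectral gap appear in~\cite{ST}. Coset complexes of unipotent groups are studied in~\cite{AH}, and part a) for trivial $V$ in the linear case follows from Suslin's acyclicity theorem~\cite{Su2}. Corollary~\ref{leav} is modelled on the treatment of Thompson groups in~\cite{SW}; for other results on groups over $L$ see~\cite{Kh}.

There are four sections. The first contains two facts on Volodin spaces. In the second we show that the fixed spaces of two subgroups of corank one are almost orthogonal, uniformly in the ring. In the third we derive all the results from a technical lemma on restriction maps. The fourth proves that lemma.

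\section{Steinberg groups and Volodin spaces}

From now on $R$ is as in the Main Theorem, and we treat both cases together. For $S\subseteq[n]=\{1,\ldots,n\}$ let $\Phi_S$ consist of the roots $\eps_s-\eps_t$ in the linear case, and of the roots $\pm\eps_s\pm\eps_t$, $\pm2\eps_s$ in the symplectic case, where $s\neq t$ run over $S$. The {\it support} of a root is the set of the one or two indices occurring in it.

Let $\E_S$ be the matrix group generated by the elementary transvections $T_\alpha(a)$, $\alpha\in\Phi_S$, $a\in R$. Let $\St_S$ be the Steinberg group, with generators $X_\alpha(a)$. We write $n$ for $[n]$ and $n\sm J$ for $[n]\sm J$ in subscripts. Thus in the symplectic case $\E_n$ and $\St_n$ now stand for $\Ep_{2n}(R)$ and $\St\Sp_{2n}(R)$.

A set of roots $\Psi$ is {\it unipotent} if it lies in an open half-space and contains every root which is a sum of two of its elements. Let $U_\Psi$ be generated by the $T_\alpha(a)$, $\alpha\in\Psi$. We use the following standard facts. For any fixed order on $\Psi$, each element of $U_\Psi$ is uniquely a product $\prod_{\alpha\in\Psi}T_\alpha(a_\alpha)$. One has $U_\Psi\cap U_{\Psi'}=U_{\Psi\cap\Psi'}$. The corresponding subgroup of $\St_n$ maps isomorphically onto $U_\Psi$, and we identify the two.

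\begin{df}
The {\it Volodin space} $\X_S$ is the union of the simplicial sets $BU_\Psi\subseteq B\E_S$ over all unipotent $\Psi\subseteq\Phi_S$.
\end{df}

By van Kampen's theorem $\pi_1\X_S=\St_S$. Also $\X_S\cap\X_T=\X_{S\cap T}$, and $\X_S\times\X_T\subseteq\X_{S\cup T}$ for disjoint $S$ and $T$.

\begin{lm}\label{support}
Let $j\geq1$, let $M\subseteq[n]$ have $2j+1$ elements, and put $\X'=\bigcup_{i\in M}\X_{n\sm i}$. Then $H^q(\X_n,\X';V)=0$ for $q\leq j$ and every $\St_n$-module $V$.
\end{lm}
\begin{proof}
By Mayer--Vietoris for the cover by the $BU_\Psi$, it suffices to treat the pair $(BU,\,BU\cap\X')$ for $U=U_\Psi$. For $J\subseteq M$ let $U^J$ be the subgroup given by the roots of $\Psi$ whose support misses $J$.

The preimage of $BU\cap\X'$ in the universal cover of $BU$ is a union of contractible pieces indexed by the cosets $uU^{\{i\}}$. Their non-empty intersections are contractible. So this preimage is equivalent to the nerve $\mathcal C$, whose simplices are the cosets $uU^J$ with $J\neq\varnothing$. We have to prove that $\tilde H_q(\mathcal C)=0$ for $q<j$.

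List $\Psi$ as $\beta_1,\beta_2,\ldots$ so that a linear form positive on $\Psi$ is non-decreasing, and write $u=\prod T_{\beta_k}(a_k)$. Right multiplication by $T_{\beta_k}(b)$ keeps $a_1,\ldots,a_{k-1}$ and adds $b$ to $a_k$. Hence each coset of $U^J$ has exactly one representative $u$ for which
$$
J\text{ meets the support of every }\beta_k\text{ with }a_k\neq0.\eqno(*)
$$
Thus the simplices of $\mathcal C$, including the empty one, are the pairs $(u,J)$ satisfying~$(*)$.

Attach to $u$ the word in $0$ and $1$ recording which $a_k$ are non-zero. For $J'\subseteq J$, the corresponding face of $(u,J)$ is $(u,J')$ if this pair satisfies~$(*)$. Otherwise the first offending coordinate gets erased and the earlier ones are kept, so the word decreases lexicographically. This gives a finite filtration of the augmented chain complex of $\mathcal C$.

In the associated graded complex, $u=1$ contributes the acyclic augmented complex of the simplex $\Delta$ on $M$. Each $u\neq1$ contributes the chains of a pair $(\Delta,K_u)$, where $K_u$ is the union of the faces $M\sm\mathrm{supp}\,\beta_k$ with $a_k\neq0$. Since $|M|>2j$, any $j$ of these faces have a common vertex. By the nerve theorem $\tilde H_q(K_u)=0$ for $q\leq j-2$. Therefore $H_q(\Delta,K_u)=0$ for $q<j$.
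\end{proof}

\begin{lm}\label{trivial}
For $S=[n]\sm i$ and $q>0$ the map $H_q(\X_S,\QQ)\to H_q(\X_n,\QQ)$ is zero.
\end{lm}
\begin{proof}
The group $U_\Psi$ has a central series whose factors are copies of $R$, and $H_*(R,\QQ)=\bigwedge^*(R\otimes\QQ)$. By the Hochschild--Serre and Mayer--Vietoris spectral sequences, replacing $R$ by $R\otimes\QQ$ does not change the groups in question. So we may take $R$ to be a $\QQ$-algebra; finite generation is not needed in this lemma.

Fix $s\in S$ and put $\alpha=\eps_s-\eps_i$. For $y\in\mathbb R^n$ with $y_s=y_i$, let $\Psi(y)$ be the set of roots positive on $y$. Let $\X^\alpha$ be the union of all these $BU_{\Psi(y)}$. It contains $\X_S$.

An element $g=T_{\pm\alpha}(a)$ normalises every $U_{\Psi(y)}$, and $\Psi(y)$ stays unipotent after adding the root of $g$. So conjugation by $g$ preserves $\X^\alpha$, and the usual homotopy between it and the identity takes place inside $\X_n$. Hence $H_q(\X^\alpha)\to H_q(\X_n)$ is invariant under the group generated by all such $g$. This group contains the diagonal matrix $h_s=\alpha^\vee(2)$.

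Consequently our map factors through the coinvariants of the group $H$ generated by the $h_s$, $s\in S$. Conjugation by $h_s$ multiplies the root subgroup of $\beta=\sum b_t\eps_t\in\Phi_S$ by $2^{b_s}$. Therefore $H_r(U_\Psi,\QQ)$ has a finite filtration on whose factors $H$ acts through sums of $r$ roots of $\Psi$. For $r>0$ these characters are non-trivial.

In the Mayer--Vietoris spectral sequence for $\X_S$ the row $r=0$ gives the homology of a simplex. So $H_q(\X_S,\QQ)$ has a finite filtration with non-trivial characters on the factors, and its coinvariants vanish.
\end{proof}

\section{Fixed vectors}

Let $V$ be a unitary representation of $\St_n$, for example one coming from $\E_n$. For a subgroup $H$ let $P_H$ be the orthogonal projection onto $V^H$. We write $P_S$ for the projection onto the vectors fixed by $\St_S$. Put $\theta(m)=2^{(7-m)/2}$.

\begin{lm}\label{angle}
If $|S|\geq3$ and $a\neq b$ lie in $S$, then $\|P_{S\sm a}P_{S\sm b}-P_S\|\leq\theta(|S|)$.
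\end{lm}
\begin{proof}
We may assume that $S=[n]$, $a=1$, $b=2$ and $P_S=0$. Put $V_i=P_{n\sm i}V$ and $\delta=2^{(3-n)/2}$. It is enough to show that $|\lan v,w\ran|\leq3\delta\|v\|\|w\|$ for $v\in V_1$, $w\in V_2$.

Let $U_i^+$ and $U_i^-$ correspond to the roots in which $\eps_i$ has positive, respectively negative, coefficient. Let $P_i^\pm$ be the projections onto their fixed vectors. They commute with $\St_{n\sm i}$, so they preserve $V_i$.

Let $U$ be one of $U_1^\pm$ and put $P=P_U$. Let $U_0\leq U$ be given by the roots whose support misses $2$. Let $Z\leq U_0$ be the long root subgroup of $U$ in the symplectic case, and $Z=1$ in the linear case. Then $U/Z$ is abelian. We first claim that
\begin{equation}\label{A1}
|\lan(1-P)v,\,w\ran|\leq\delta\,\|(1-P)v\|\,\|(1-P)w\|\qquad(v\in V_1,\ w\in V_2).
\end{equation}
Since $U_0$ fixes $w$, the left side equals $|\lan(P_{U_0}-P)v,\,(1-P)w\ran|$. Let $\mu$ be the spectral measure of $(P_Z-P)v$ on the dual group of $U/Z$. It is invariant under $\St_{n\sm1}$, and its total mass is at most $\|(1-P)v\|^2$. The number $\|(P_{U_0}-P)v\|^2$ is the measure of the set of non-trivial characters which are trivial on $U_0$.

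Now $U/Z$ is a sum of one or two copies of $R^{n-1}$, with coordinates $2,\ldots,n$. The elements $X_{\eps_s-\eps_t}(\pm1)$, $s,t\geq2$, act on each copy by elementary operations. A character from our set restricts to $(\chi,0,\ldots,0)$, $\chi\neq0$, on one of the copies. Fix the copy, and add the coordinate $\chi$ to the coordinates in a subset of $\{3,\ldots,n\}$. This produces $2^{n-2}$ disjoint translates. So our set carries at most the fraction $2\cdot2^{2-n}=\delta^2$ of the mass, and~\eqref{A1} follows.

Next we claim that if $w\in V_2$ is fixed by $U_2^\eta$ for a sign $\eta$, then
\begin{equation}\label{A2}
\|(1-P)w\|\leq\|(1-P_2^{-\eta})w\|.
\end{equation}
Indeed, $U=U'U''$, where $U'=U_0\,(U\cap U_2^\eta)$ is normal in $U$ and fixes $w$, and $U''=U\cap U_2^{-\eta}$. Hence $Pw=P_{U''}w$, which is at least as close to $w$ as $P_2^{-\eta}w$. Both claims also hold with the indices $1$ and $2$ interchanged.

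Take unit vectors $v_0\in V_1$ and $w_0\in V_2$. Define $v_1,v_2,\ldots$ by applying $P_1^+$ and $P_1^-$ alternately, and $w_1,w_2,\ldots$ by applying $P_2^+$ and $P_2^-$ alternately. Put $a_k=\|v_k-v_{k+1}\|$ and $b_k=\|w_k-w_{k+1}\|$. Then $\sum a_k^2\leq1$ and $\sum b_k^2\leq1$.

By von Neumann's theorem on alternating projections, $v_k$ converges to a vector of $V_1$ fixed by $U_1^+$ and $U_1^-$. This vector is fixed by $\St_n$, so it is zero. Hence
$$
\lan v_0,w_0\ran=\sum_{k\geq0}\lan v_k-v_{k+1},\,w_k\ran+\sum_{k\geq0}\lan v_{k+1},\,w_k-w_{k+1}\ran.
$$
By~\eqref{A1} and~\eqref{A2}, the terms of the first sum are bounded by $\delta$ for $k=0$ and by $\delta a_kb_k$ for $k\geq1$. Those of the second sum are bounded by $\delta a_{k+1}b_k$. The Cauchy--Schwarz inequality gives the bound $3\delta$.
\end{proof}

We apply this estimate to two complexes, one for Volodin spaces and one for groups.

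\begin{df}
For $M\subseteq[n]$ put $C^p=\bigoplus P_{n\sm J}V$, the sum being over $J\subseteq M$ with $|J|=p$. The differential $\partial$ is the alternating sum of the inclusions.
\end{df}

\begin{lm}\label{cube}
If $1\leq p<|M|$ and $p\,\theta(n-p+1)<1$, then $C^*$ is exact at $C^p$.
\end{lm}
\begin{proof}
Write $\Delta=\partial^*\partial+\partial\partial^*$ on $C^p$ as a block matrix. The diagonal block at $J$ is $(|M|-p)+\sum_{i\in J}P_{n\sm(J\sm i)}\geq|M|-p$. The block at $(J,J')$, $J\neq J'$, vanishes unless $|J\cap J'|=p-1$. In that case it is
$$
\pm\big(P_{n\sm J}P_{n\sm J'}-P_{n\sm(J\cap J')}\big).
$$
Every row and column has $p(|M|-p)$ such blocks, each of norm at most $\theta(n-p+1)$. So $\Delta$ is invertible. It is self-adjoint and preserves $\ker\partial$, hence it is invertible on $\ker\partial$, where it equals $\partial\partial^*$.
\end{proof}

For $1\leq i\leq p+1\leq n$ let $g_{p,i}\in\SL_{p+1}(\ZZ)$ be the signed permutation matrix taking $(e_1,\ldots,e_p)$ to $(e_1,\ldots,\widehat{e_i},\ldots,e_{p+1})$. We view it as an element of $\E_{p+1}$, through the hyperbolic embedding in the symplectic case.

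\begin{df}
Let $V$ be a unitary representation of $\E_n$. Put $\E_{(p)}=\E_{\{p+1,\ldots,n\}}$ and $F^p=V^{\E_{(p)}}$. The differential $\partial\colon F^p\to F^{p+1}$ is $\sum_{i=1}^{p+1}(-1)^ig_{p,i}$.
\end{df}

\begin{lm}\label{row}
If $p\geq1$ and $p\,\theta(n-p+1)<1$, then $F^*$ is exact at $F^p$.
\end{lm}
\begin{proof}
Let $Q_p$ be the projection onto $F^p$, and put $\tau=g_{p,p}\in\E_{(p-1)}$. We have $g_{p,p+1}=1$. For $i\leq p$ we have $g_{p,i}=g_{p-1,i}\,\tau$, and $g_{p-1,i}$ commutes with $Q_p$. For a cocycle $v\in F^p$ the equality $Q_p\partial v=0$ thus gives the first of the formulas
$$
(-1)^pv=\sum_{i\leq p}(-1)^ig_{p-1,i}\,Q_p\tau v,\qquad
\partial Q_{p-1}v=\sum_{i\leq p}(-1)^ig_{p-1,i}\,Q_{p-1}\tau v.
$$
The second holds because $Q_{p-1}\tau=Q_{p-1}$. The vector $\tau v$ is fixed by $\E_{\{p,\,p+2,\ldots,n\}}$, so Lemma~\ref{angle} yields
$$
\|v-(-1)^p\partial Q_{p-1}v\|\leq p\,\theta(n-p+1)\|v\|.
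$$
The vector on the left is again a cocycle. Iterating and summing a geometric series, we see that $v$ is a coboundary.
\end{proof}

\section{Vanishing theorem}

The following lemma is proved in Section~4.

\begin{lm}[Restriction map]\label{res}
Let $\Y_S$ denote either $\X_S$ for all $S$, or $B\E_S$ for all $S$. Let $V$ be a unitary representation of $\pi_1\Y_n$ without non-zero fixed vectors. If $j\geq1$ and $|S|=n-(4j+2)>0$, then the map $H^j(\Y_n,V)\to H^j(\Y_S,V)$ is zero.
\end{lm}

We show by induction on $j$ that cohomology classes are detected by these restrictions. The case $j=1$ of both parts of the Main Theorem is property~(T). For $j\geq2$ we use two numerical facts. First, $N(j)-N(j-1)=4j+3$. Second, if $n\geq N(j-1)+2=2j^2+j+3$, then
\begin{equation}\label{small}
p\,\theta(n-p+1)\leq(j+1)\,2^{2-j^2}<1\qquad\text{for }p\leq j+1.
\end{equation}

\begin{proof}[Proof of the Main Theorem, part {\rm a)}]
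Let $j\geq2$ and $n\geq N(j-1)+2$. We claim that for every unitary $V$ the map
\begin{equation}\label{inj}
H^j(\X_n,V)\to\bigoplus_{i\in[n]}H^j(\X_{n\sm i},V)
\end{equation}
is injective.

Choose $M$ and $\X'$ as in Lemma~\ref{support}. Then $H^j(\X_n,V)$ embeds in $H^j(\X',V)$. Consider the Mayer--Vietoris spectral sequence
$$
E_1^{p,q}=\bigoplus_{J\subseteq M,\ |J|=p+1}H^q(\X_{n\sm J},V)\ \Longrightarrow\ H^{p+q}(\X',V).
$$
For $0<q<j$ we have $n-(j-q+1)\geq N(q)$, so $E_1^{j-q,q}=0$ by induction. Moreover $E_2^{j,0}=0$ by Lemma~\ref{cube} and~\eqref{small}. This proves the claim.

Now let $n\geq N(j)$, and split $V$ into its fixed part and the orthogonal complement. For the fixed part the map~\eqref{inj} is zero by Lemma~\ref{trivial}. For the complement, apply the claim $4j+2$ times. It embeds $H^j(\X_n,V)$ in the sum of the groups $H^j(\X_S,V)$ with $|S|=n-(4j+2)$. This embedding is zero by Lemma~\ref{res}.
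\end{proof}

For groups, Lemma~\ref{support} is replaced by the usual complexes of homological stability. In the linear case a {\it frame} is a pair $(v,f)$ of a vector in $R^n$ and a linear form with $f(v)=1$. Two frames are orthogonal if $f(v')=f'(v)=0$. In the symplectic case a frame is a hyperbolic pair in $R^{2n}$, and orthogonality has its usual meaning. The standard basis gives frames $b_1,\ldots,b_n$. Sequences of pairwise orthogonal frames form a semi-simplicial set.

\begin{df}
Let $d\geq0$. We call $R$ {\it $d$-stable} if for all $n\geq d+5$ this semi-simplicial set has an $\E_n$-invariant semi-simplicial subset $\W_n$ such that
\begin{enumerate}
\item $\tilde H_q(\W_n,\QQ)=0$ for $2q\leq n-d-5$;
\item for $p\leq n-d-3$ the sequences of length $p$ in $\W_n$ form the orbit of $(b_1,\ldots,b_p)$, and the stabiliser of this sequence is $\E_{(p)}$.
\end{enumerate}
\end{df}

A commutative Noetherian ring of dimension $d$ is $d$-stable, with $\W_n$ the set of all sequences. Indeed, this set is $\lfloor(n-d-5)/2\rfloor$-connected. This follows from Charney's theorem~\cite{Ch} (see also~\cite[\S5]{RW}) in the linear case, and from~\cite[\S7]{MK} in the symplectic one. Condition b) follows from cancellation in ranks $m\geq d+3$, together with the bijectivity of the stabilisation maps on $\GL_m/\E_m$ and $\Sp_{2m}/\Ep_{2m}$ for such $m$ (see~\cite{Ba,Va1,Va2}).

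Part b) of the Main Theorem is therefore contained in the next lemma.

\begin{lm}\label{groups}
Let $R$ be $d$-stable.
\begin{enumerate}
\item The map $H_q(\E_{n-1},\QQ)\to H_q(\E_n,\QQ)$ is bijective for $n\geq3q+d+6$.
\item If $n\geq N(j)+d$ and $V$ is a unitary representation of $\E_n$ without non-zero fixed vectors, then $H^q(\E_n,V)=0$ for $q\leq j$.
\end{enumerate}
\end{lm}
\begin{proof}
For a $\QQ[\E_n]$-module $V$, the augmented chain complex of $\W_n$ gives a first quadrant spectral sequence with
$$
E_1^{p,q}=H^q(\E_{(p)},V)\qquad(0\leq p\leq n-d-3).
$$
It converges to zero in total degrees at most $r+1$ whenever $2r\leq n-d-5$. Since $g_{p,i}$ centralises $\E_{(p+1)}$, the differential $d_1$ is restriction followed by the action of $\sum(-1)^ig_{p,i}$ on the coefficients.

Part a) is the standard argument. Take $V=\QQ$ and use induction on $q$. Up to sign, $d_1$ is the restriction for even $p$, and it is zero for odd $p$. A row $q'<q$ is exact at all $p\leq q+2-q'$, because $n-p\geq3q'+d+6$ there. Hence $E_2^{0,q}$ and $E_2^{1,q}$ survive to the limit, so both vanish. This is the dual of a).

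For b), let $j\geq2$ and $n\geq N(j-1)+d+2$, and let $V$ be any unitary representation. We check that $E_2^{p,q}=0$ for $q<j$ and $p=j+1-q$. For $q=0$ this follows from Lemma~\ref{row} and~\eqref{small}.

For $q>0$ we have $n-p\geq N(q)+d\geq3q+d+6$. The row $q$ contains the subcomplex with terms $H^q(\E_{(r)},F^r)$. At $r=p$ this is the whole of $E_1^{p,q}$, by induction on $j$. At $r=p-1,\,p,\,p+1$, part a) identifies the subcomplex with $\Hom_\QQ(H_q(\E_n,\QQ),F^*)$. This is exact at $p$ by Lemma~\ref{row}.

It follows that $E_2^{0,j}=0$, that is, $H^j(\E_n,V)\to H^j(\E_{(1)},V)$ is injective. If $n\geq N(j)+d$, we can apply this $4j+2$ times and conclude by Lemma~\ref{res}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{two} and~\ref{frob}]
The group $H^2(\pi_1\X_n,V)$ embeds in $H^2(\X_n,V)$, and $N(2)=22$. So $H^2(\St_n,V)=0$. As $H^1(\St_n,V)=0$ too, the five-term exact sequence gives $H^2(\Gamma,V)\cong\Hom(\K_2,V)^\Gamma$. For commutative $R$ the group $\K_2$ is central~\cite{vdK,L1}, which proves Corollary~\ref{two}.

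By~\cite{DGLT}, a finitely presented group whose second cohomology vanishes for all unitary representations is Frobenius stable. The linear group $\St_n(R)$ is finitely presented if $R$ is and $n\geq4$, see~\cite{KM}. For $R=\ZZ[t_1,\ldots,t_m]$ and $n\geq5$ the map $\St_n(R)\to\SL_n(R)$ is onto~\cite{Su1}, and its kernel is the stable group $\K_2(R)=\ZZ/2$ by~\cite{Tu}. So Corollary~\ref{two} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{leav}]
The $\mathbb F_2$-algebra $L$ has generators $s_1,s_2,t_1,t_2$ and relations $t_is_k=\delta_{ik}$, $s_1t_1+s_2t_2=1$. We use the following known facts.
\begin{itemize}
\item For $a\neq0$ there are $x,y\in L$ with $yax=1$, see~\cite{Le}.
\item Every non-zero finitely generated projective $L$-module is isomorphic to $L$, see~\cite{Be}.
\item $\GL_n(L)$ is generated by elementary and diagonal matrices, and $\K_1(L)$ is the abelianisation of $L^\times$, see~\cite[\S2]{AGP}.
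\item All $\K$-groups of $L$ vanish, see~\cite{ABC}.
\end{itemize}
In particular $M_n(L)\cong L$, and $\E_n(L)=\GL_n(L)\cong L^\times$ for $n\geq2$. This group is infinite, and it is finitely generated by property~(T). The stable group $\GL(L)$ is acyclic. By both parts of Lemma~\ref{groups}, it remains to see that $L$ is $0$-stable.

A frame $(v,f)$ defines an idempotent $vf\in M_n(L)$, and each non-zero idempotent comes from infinitely many frames. Let $\W=\W_n$ consist of the sequences whose idempotents do not add up to $1$. Condition b) holds because the complement of such a sequence is isomorphic to $L^m$ for all $m\geq1$. For the same reason, the sequences which can be appended to a given one form a copy of $\W$. Clearly $\W\neq\varnothing$. We prove that $\tilde H_k(\W)=0$ by induction on $k\geq0$.

For idempotents write $e'\leq e$ if $e'\in eM_n(L)e$. Let $w\neq w'$ be vertices such that the idempotent of $w'$ is below that of $w$. Let $\W'$ consist of the sequences without $w'$, and $\W''$ of those without $w$ and $w'$. Filter the chains of $(\W',\W'')$ by the number of entries preceding $w$. The factors are sums of augmented chain complexes of $\W$, shifted up by at least one. So $H_k(\W',\W'')=0$ by induction. Substituting $w'$ for $w$ is a map $\W'\to\W$ which is the inclusion on $\W''$. Hence this substitution does not change the class in $\W$ of any $k$-cycle of $\W'$.

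Next, any two non-zero idempotents $e,q\in M_n(L)\cong L$ lie above orthogonal non-zero idempotents. Indeed, if $eq\neq0$, choose $x,y$ with $yeqx=1$ and put
$$
e'=eqx\,s_2t_2\,ye,\qquad q'=qx\,s_1t_1\,yeq.
$$
These are non-zero idempotents with $e'\leq e$, $q'\leq q$ and $e'q'=0$. Repeating the construction in the other order kills the other product.

Given a reduced $k$-cycle, we can therefore shrink its finitely many vertices, one at a time, until all are orthogonal to one idempotent $e\neq0$. Take a frame whose idempotent is strictly below $e$. Putting it in front of every sequence exhibits the cycle as a boundary.
\end{proof}

\section{Restriction map}

It remains to prove Lemma~\ref{res}. Put $T=[n]\sm S$, and let $\Gamma$, $\Gamma_S$, $\Gamma_T$ be the fundamental groups of $\Y_n$, $\Y_S$, $\Y_T$. The groups $\Gamma$ and $\Gamma_T$ have property~(T).

We also need Kassabov's theorem~\cite{Ka}, in the form given in~\cite[Appendix~A]{EJ} and~\cite{EJK}. Let the free product $R*R$ act on $R^2$ by upper and lower unitriangular matrices. Then {\it a unitary representation of $(R*R)\ltimes R^2$ with almost invariant vectors has a non-zero vector fixed by $R^2$.}

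Recall that if a discrete group has no almost invariant vectors in a unitary representation, then some finite sum $\sum(1-g)^*(1-g)$ is invertible there. We call such a sum a {\it Laplacian}.

Define the {\it level} of a root as the sum of its coefficients at the $\eps_t$, $t\in T$. Let $U=U^+$ and $U^-$ correspond to the roots of positive and negative level. Let $Z\leq U$ correspond to the roots of level two, so $Z=1$ in the linear case. The subgroup $Z$ is central in $U$ and lies in the image of $\Gamma_T$. The group $U/Z=\bigoplus_{t\in T}\Lambda_t$ is abelian, where $\Lambda_t$ is formed by the roots of level one which involve $\eps_t$. Each $\Lambda_t$ is stable under $\Gamma_S$.

Split $T$ into $k=2j+1$ pairs $T_1,\ldots,T_k$. For $T_a=\{t,t'\}$ let $D_a=R*R$ be the free product of the root subgroups of $\pm(\eps_t-\eps_{t'})$. Put $\Lambda^a=\Lambda_t\oplus\Lambda_{t'}$ and $D=\prod D_a$. As a $D_a$-module, $\Lambda^a$ is a finite sum of copies of $R^2$, and the other factors of $D$ act on it trivially. Thus
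$$
(D\ltimes U)/Z=G_1\times\ldots\times G_k,\qquad G_a=D_a\ltimes\Lambda^a.
$$

\begin{df}
Let $W\subseteq V^Z$ be the spectral subspace for the set of characters of $U/Z$ which are non-trivial on every $\Lambda^a$. Let $\Pi$ be the orthogonal projection of $V$ onto $W$.
\end{df}

The subspace $W$ is stable under $\Gamma_S$, $D$ and $U$.

\begin{lm}\label{fibre}
One has $H^q(D\ltimes U,W)=0$ for $q\leq j$.
\end{lm}
\begin{proof}
Each copy of $R^2$ in $\Lambda^a$ is normal in $G_a$, and $W^{\Lambda^a}=0$. So $W$ is a finite orthogonal sum of $G_a$-stable subspaces, in each of which some copy of $R^2$ has no non-zero fixed vectors. By Kassabov's theorem, some Laplacian $\Delta_a\in\ZZ[G_a]$ is invertible on $W$.

Let $A$ be a $\QQ[\prod G_a]$-module on which $r$ of the factors act trivially, say $G_1,\ldots,G_r$. We claim that
\begin{equation}\label{prod}
H^p\Big(\prod G_a,\,\Hom_\QQ(A,W)\Big)=0\qquad\text{for }p<r.
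\end{equation}
For $i\leq r$ the element $\Delta_i$ is invertible on $\Hom_\QQ(A,W)$. Hence it is invertible on the cohomology of $G_1\times\ldots\times G_{i-1}$ with these coefficients, and this cohomology has no non-zero $G_i$-invariants. By the Hochschild--Serre spectral sequence and induction on $i$, the cohomology of $G_1\times\ldots\times G_i$ vanishes in degrees below $i$. One more application of the spectral sequence adds the remaining factors and gives~\eqref{prod}.

The group $Z$ acts trivially on $W$, so $H^m(Z,W)=\Hom_\QQ\big(\bigwedge^m(Z\otimes\QQ),W\big)$. Write $Z=\bigoplus_{a\leq b}Z_{ab}$, where $Z_{ab}$ is formed by the roots $\eps_t+\eps_{t'}$ with $t\in T_a$, $t'\in T_b$. This is a decomposition of modules, and only $G_a$ and $G_b$ can act non-trivially on $Z_{ab}$. So $\bigwedge^m(Z\otimes\QQ)$ is a finite direct sum of modules, on each of which at least $k-2m$ factors act trivially.

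If $p+m\leq j$, then $p<k-2m$. Thus $H^p\big(\prod G_a,H^m(Z,W)\big)=0$ by~\eqref{prod}, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{res}]
Let $c\in H^j(\Y_S,V)$ be the restriction of a class on $\Y_n$. The algebra of bounded operators on $V$ commuting with $\Gamma_S$ acts on $H^j(\Y_S,V)$. The annihilator $\mathfrak a$ of $c$ is a left ideal, and we must show that $1\in\mathfrak a$.

We use the following observation three times. If a self-adjoint operator in $\mathfrak a$ is invertible on a closed subspace and zero on its orthogonal complement, then the projection onto this subspace lies in $\mathfrak a$.

{\it Step 1.} The class $c$ extends to $\Y_S\times\Y_T$, so it is fixed by every $\gamma\in\Gamma_T$. Hence $\mathfrak a$ contains all Laplacians of $\Gamma_T$. By property~(T), $1-P_T\in\mathfrak a$. Since $P_ZP_T=P_T$, also $1-P_Z\in\mathfrak a$.

{\it Step 2.} Let $\bar D$ be the image of $D$ in $\E_T$. Inside $B\bar D$ take the product $\mathcal D$, over all $a$, of the wedges $BR\vee BR$ formed by the two root subgroups of $D_a$. It is a $K(D,1)$. Let $\Y'$ be the preimage of $\Y_S\times\mathcal D$ under the fibration
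$$
B\big((\E_S\times\bar D)\ltimes U\big)\to B(\E_S\times\bar D).
$$
A unipotent set of roots of level zero stays unipotent after adding all roots of positive level. Therefore $\Y_S\subseteq\Y'\subseteq\Y_n$, for both meanings of $\Y$.

The space $\Y'$ fibres over $\Y_S$ with fibre $K(D\ltimes U,1)$, and its fundamental group preserves $W$. By Lemma~\ref{fibre} and the Serre spectral sequence, $H^j(\Y',W)=0$. As $c$ extends to $\Y'$, we get $\Pi\in\mathfrak a$.

{\it Step 3.} By the first two steps, $\gamma\Pi\gamma^{-1}\in\mathfrak a$ for all $\gamma\in\Gamma_T$. Take for $\gamma$ products of root elements for the roots $\eps_t-\eps_{t'}$ with $t,t'\in T$ and parameters $\pm1$. They normalise $U$ and $Z$, and they act on characters $(\chi_t)_{t\in T}$ of $U/Z$ by elementary operations.

Given a non-trivial character, add one of its non-zero coordinates to all the zero ones. The result is non-trivial on every $\Lambda^a$, and only finitely many elements $\gamma$ occur in this way. So finitely many of the spectral projections $\gamma\Pi\gamma^{-1}$ cover all non-trivial characters. Their sum is invertible on $(P_Z-P_U)V$ and zero on its complement. Hence $P_Z-P_U\in\mathfrak a$, and so $1-P_{U^+}\in\mathfrak a$.

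The same argument gives $1-P_{U^-}\in\mathfrak a$. In the linear case one applies Kassabov's theorem to the opposite ring here.

{\it Step 4.} We now know that $\mathfrak a$ contains the positive operator
$$
\Theta=(1-P_T)+(1-P_{U^+})+(1-P_{U^-}).
$$
The subgroups $\Gamma_T$, $U^+$ and $U^-$ generate $\Gamma$. Indeed, they contain all root subgroups outside $\Phi_S$, and those inside $\Phi_S$ are obtained from the Steinberg commutator relations. If $\Theta$ were not invertible, there would be unit vectors $v_m$ with $\lan\Theta v_m,v_m\ran\to0$. They would be almost invariant under these three subgroups, hence under $\Gamma$. This contradicts property~(T), because $V^\Gamma=0$. So $\Theta$ is invertible and $c=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} H. Abels, S. Holz, Higher generation by subgroups, J. Algebra 160 (1993).
\bibitem{ABC} P. Ara, M. Brustenga, G. Corti\~nas, $K$-theory of Leavitt path algebras, M\"unster J. Math. 2 (2009).
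\bibitem{AGP} P. Ara, K. Goodearl, E. Pardo, $K_0$ of purely infinite simple regular rings, $K$-Theory 26 (2002).
\bibitem{BS} U. Bader, R. Sauer, Higher Kazhdan property and unitary cohomology of arithmetic groups, arXiv:2308.06517.
\bibitem{Ba} H. Bass, Algebraic $K$-theory, Benjamin, 1968.
\bibitem{BHV} B. Bekka, P. de la Harpe, A. Valette, Kazhdan's property (T), Cambridge Univ. Press, 2008.
\bibitem{Be} G. Bergman, Coproducts and some universal ring constructions, Trans. Amer. Math. Soc. 200 (1974).
\bibitem{Ch} R. Charney, On the problem of homology stability for congruence subgroups, Comm. Algebra 12 (1984).
\bibitem{DGLT} M. De Chiffre, L. Glebsky, A. Lubotzky, A. Thom, Stability, cohomology vanishing, and nonapproximable groups, Forum Math. Sigma 8 (2020).
\bibitem{DJ} J. Dymara, T. Januszkiewicz, Cohomology of buildings and their automorphism groups, Invent. Math. 150 (2002).
\bibitem{EJ} M. Ershov, A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, Invent. Math. 179 (2010).
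\bibitem{EJK} M. Ershov, A. Jaikin-Zapirain, M. Kassabov, Property (T) for groups graded by root systems, Mem. Amer. Math. Soc. 249 (2017).
\bibitem{Ga} H. Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973).
\bibitem{GMV} F. Grunewald, J. Mennicke, L. Vaserstein, On symplectic groups over polynomial rings, Math. Z. 206 (1991).
\bibitem{vdK} W. van der Kallen, Another presentation for Steinberg groups, Indag. Math. 39 (1977).
\bibitem{Ka} M. Kassabov, Universal lattices and unbounded rank expanders, Invent. Math. 170 (2007).
\bibitem{Kh} Huynh Viet Khanh, General linear and Steinberg groups over the Leavitt algebra $L_{\mathbb F_2}(1,2)$, arXiv:2609.08428.
\bibitem{KM} S. Krsti\'c, J. McCool, Presenting $\GL_n(k\langle T\rangle)$, J. Pure Appl. Algebra 141 (1999).
\bibitem{L1} A. Lavrenov, Another presentation for symplectic Steinberg groups, J. Pure Appl. Algebra 219 (2015).
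\bibitem{L2} A. Lavrenov, A local--global principle for symplectic $\K_2$, arXiv preprint, 2016.
\bibitem{Le} W. Leavitt, The module type of homomorphic images, Duke Math. J. 32 (1965).
\bibitem{Mi} M. Mimura, Superintrinsic synthesis in fixed point properties, arXiv:1505.06728.
\bibitem{MK} B. Mirzaii, W. van der Kallen, Homology stability for unitary groups, Doc. Math. 7 (2002).
\bibitem{RW} O. Randal-Williams, N. Wahl, Homological stability for automorphism groups, Adv. Math. 318 (2017).
\bibitem{ST} R. Sauer, W. Thumann, $L^2$-invisibility and a class of local similarity groups, Compos. Math. 150 (2014).
\bibitem{Sh1} Y. Shalom, Bounded generation and Kazhdan's property (T), Publ. Math. IH\'ES 90 (1999).
\bibitem{Sh2} Y. Shalom, The algebraization of Kazhdan's property (T), Proc. ICM 2006, vol.~II.
\bibitem{Su1} A. Suslin, On the structure of the special linear group over polynomial rings, Math. USSR Izv. 11 (1977).
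\bibitem{Su2} A. Suslin, On the equivalence of $K$-theories, Comm. Algebra 9 (1981).
\bibitem{SW} M. Szymik, N. Wahl, The homology of the Higman--Thompson groups, Invent. Math. 216 (2019).
\bibitem{Tu} M. Tulenbaev, The Steinberg group of a polynomial ring, Math. USSR Sb. 45 (1983).
\bibitem{Va1} L. Vaserstein, On the stabilization of the general linear group over a ring, Math. USSR Sb. 8 (1969).
\bibitem{Va2} L. Vaserstein, Stabilization of unitary and orthogonal groups over a ring with involution, Math. USSR Sb. 10 (1970).
\bibitem{Va} L. Vaserstein, Bounded reduction of invertible matrices over polynomial rings by addition operations, preprint, 2006.
\end{thebibliography}

\end{document}
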